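\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{mresult}[theorem]{Main Result}
\newcommand{\step}[1]{\par\noindent\emph{\underline{#1}}\,: }
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\tfrac12}

\title{A stability result for solitary waves of arbitrary speed\\ in Lennard-Jones and related atomic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Fermi-Pasta-Ulam-Tsingou chains whose superquadratic potential satisfies $V'''>0$ and $4V''V''''\le5(V''')^2$ under compression. This class contains the Lennard-Jones, Morse, Toda, and cubic chains, and granular chains with any positive precompression. We prove that there is exactly one solitary wave for each positive energy, that the energy increases strictly with the speed, and that all these waves are asymptotically stable. There is no restriction on the amplitude and no spectral or transversality hypothesis. A Darboux transformation, which does not require integrability, reduces the problem to a bound for one Krein-Rutman eigenvalue, and we derive this bound from the conservation laws of the chain.
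\end{abstract}

\noindent Keywords: \emph{Hamiltonian lattice waves, asymptotic stability, nonlinear eigenvalue problems, Darboux transformations, Krein-Rutman theorems}

\noindent MSC (2010): 37K60, 37K45, 47J10

\section{Introduction}

Solitary waves are a basic mechanism of energy transport in nonlinear lattices. Their standard model is the Fermi-Pasta-Ulam-Tsingou (FPUT) chain
\begin{equation}\label{chain}
\dot p_j=f(r_{j-1})-f(r_j),\qquad \dot r_j=p_j-p_{j+1},\qquad f=V',
\end{equation}
where $p_j$ is the velocity of a particle and $r_j$ the compression of a bond. The ansatz $p_j=v(j-ct)$, $r_j=u(j+\hf-ct)$ with localized profiles gives
\begin{equation}\label{tw}
c\,v=Aw,\qquad c\,u=Av,\qquad w:=f(u),\qquad (Ag)(x):=\int_{x-1/2}^{x+1/2}g(y)\dd y .
\end{equation}
This is the nonlinear eigenvalue problem
\begin{equation}\label{ev}
c^2u=a*f(u),\qquad a(x)=\max\{0,1-|x|\}.
\end{equation}
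One wants to know whether its solutions are unique, how they depend on $c$, and whether they are stable under \eqref{chain}. We answer these questions at all supersonic speeds for a class of potentials that includes the usual atomic and granular models.

\paragraph{Earlier work on lattice waves}
The existence of solitary waves is due to Friesecke and Wattis \cite{FW94}, and unimodal profiles were constructed in \cite{Her10}. Friesecke and Pego developed the stability theory \cite{FP99,FP02,FP04} and verified its hypotheses near the speed of sound, where the Korteweg-de Vries (KdV) equation governs the dynamics. See \cite{HW08,Miz09,Yam26} for further results in that regime. Mizumachi and Pego \cite{MP08} treated all speeds in the integrable Toda chain by a linearized B\"acklund transformation. Herrmann and Matthies \cite{HM19} proved stability for Lennard-Jones-type potentials at sufficiently large speed and pointed out that moderate speeds remain open. In \cite{HM20}, which is our starting point, they conjectured the uniqueness of unimodal solutions to equations like \eqref{ev} and proved it for bilinear $f$ by Krein-Rutman arguments.

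\paragraph{Problems and discussion}
The Friesecke-Pego theory needs two inputs. The energy
\[
H=\int_\R \hf v^2+V(u)\dd x
\]
must satisfy $\mathrm dH/\mathrm dc\neq0$, and the linearized chain must have no Floquet multipliers of modulus $\ge1$ apart from the two neutral ones. Sign changes of $\mathrm dH/\mathrm dc$ do occur in Hamiltonian lattices and mark the onset of instability \cite{CKVX17,XCKV18}. Convexity of $f$ cannot be expected to exclude them: for $f(r)=r+r^p$, the formal long-wave scaling gives $H\sim(c-1)^{2/(p-1)-1/2}$, which decreases if $p>5$. An unconditional theorem therefore requires a quantitative condition on $V$, and a way to use it without knowing the profile.

\paragraph{Assumptions and results}
We normalize the speed of sound to $1$.

\begin{assumption}[properties of the potential]\label{ass}
$V$ is smooth on a neighborhood of $[0,R)$, where $0<R\le\infty$. It satisfies $V(0)=f(0)=0$, $f'(0)=1$, $V(r)/r^2\to\infty$ as $r\nearrow R$, and
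\begin{equation}\label{cond}
f''>0,\qquad 4f'f'''\le5(f'')^2\qquad\text{on }[0,R).
\end{equation}
\end{assumption}

The last inequality reads $(\log f')''\le\frac14((\log f')')^2$. Up to normalization, the following forces are admissible.
\begin{enumerate}
\item The Toda force $e^r-1$, the Morse force $e^{2r}-e^r$, and the precompressed Hertz force $(r_0+r)^p-r_0^p$ with any $r_0>0$ and $p>1$. In these cases $\log f'$ is concave.
\item The forces $(1-r)^{-m-1}-(1-r)^{-n-1}$ with $m\ge2$ and $-1\le n<m$. These include the Lennard-Jones case $(m,n)=(12,6)$ and the repulsive power laws ($n=-1$). Indeed, $\log f'=\Phi(-\log(1-r))$ with $\Phi''\le0$ and $\Phi'\ge4$, so $\Phi''+\Phi'\le\frac14(\Phi')^2$.
\item The polynomials $r+\alpha r^2+\beta r^3$ with $\alpha>0$ and $0\le\beta\le\frac56\alpha^2$.
\end{enumerate}

A \emph{solitary wave} with speed $c>1$ is a continuous solution $u\not\equiv0$ to \eqref{ev} with $0\le u<R$ and $u(\pm\infty)=0$. We merge the variables into one sequence by $y_{2j}=p_j$, $y_{2j+1}=r_j$, and write $y^c(t)$ for the lattice solution generated by an even solitary wave.

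\begin{mresult}[uniqueness, monotonicity, and stability at all speeds]\label{main}
Under Assumption \ref{ass} the following statements hold.
\begin{enumerate}
\item For each $c>1$ there is, up to shifts, exactly one solitary wave. It is even, unimodal, exponentially localized, and depends smoothly on $c$.
\item We have $H'(c)>0$ for all $c>1$, and $H$ maps $(1,\infty)$ onto $(0,\infty)$.
\item Every wave is asymptotically stable. More precisely, for each $c>1$ and each sufficiently small $\nu>0$ there are $C,\eps,\delta_0>0$ with the following property. If a solution to \eqref{chain} satisfies
\[
\|y(0)-y^c(0)\|_{\ell^2}\le\sqrt\delta,\qquad \|e^{\nu n/2}(y_n(0)-y_n^c(0))\|_{\ell^2}\le\delta\le\delta_0,
\]
then there exist $c_*,t_*$ with $|c_*-c|+|t_*|\le C\delta$ such that, for all $t\ge0$,
\[
\|y(t)-y^{c_*}(t+t_*)\|_{\ell^2}\le C\sqrt\delta,\qquad
\|e^{\nu(n/2-c_*t)}(y_n(t)-y_n^{c_*}(t+t_*))\|_{\ell^2}\le C\delta e^{-\eps t}.
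\]
\end{enumerate}
\end{mresult}

We do not treat periodic waves, and the purely quartic chain $f=r+\beta r^3$ is not covered by \eqref{cond}.

\paragraph{Proof strategy and organization of paper}
Write $g_\pm(x):=g(x\pm\hf)$. The central objects are the \emph{reduced stiffness profiles} and a positivity preserving operator on $L^2(\R)$:
\begin{equation}\label{defm}
m_0:=\frac{w_+w_-}{v^2},\qquad m_1:=f'(u)\,\frac{v_+v_-}{w^2},\qquad \cB:=\sqrt{m_0}\,A\sqrt{m_1}.
\end{equation}
We construct the branch of waves in \S\ref{s:non} and prove $\|\cB\|<c$ along the whole branch in \S\ref{s:lin}. In \S\ref{s:stab} we remove the neutral modes by a transformation that turns the linearized chain into one with coefficients $m_0,m_1$. Iterating the same transformation shows that $\|\cB\|<c$ forces the remaining multipliers into the open unit disc. The appendix treats the limit $c\searrow1$.

Several ideas come from elsewhere. We use moving planes in integral form \cite{CLO06}, positivity on odd functions as in \cite{HM20}, uniqueness by nondegeneracy and continuation as in \cite{FL13}, and the KdV rescaling of \cite{FP99}. Our transformation is of Darboux-Moutard type. See \cite{NS97} for discrete Moutard transformations, and \cite{CGNT07,MP08} for the removal of neutral modes by conjugation at explicitly known solitons. The step from linear to nonlinear stability is quoted from \cite{FP02}.

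\section{Nonlinear eigenfunctions for the tent map kernel}\label{s:non}

Let $N(r):=f(r)-r$, which is nonnegative on a neighborhood of $[0,R)$. For bounded $u$, equation \eqref{ev} is equivalent to
\begin{equation}\label{fix}
u=G*N(u),\qquad G:=\sum_{n\ge1}c^{-2n}a^{*n}.
\end{equation}
The kernel $G$ is continuous, even, positive, and strictly decreasing on $(0,\infty)$. We define $\kappa>0$ by $c\,\kappa=2\sinh(\kappa/2)$.

\begin{lemma}[resolvent kernel]\label{l:G}
For each $c_1>1$ there are $C,\eps>0$ such that for all $1<c\le c_1$
\[
G=\gamma e^{-\kappa|x|}+\tilde G,\qquad |\tilde G|+|\tilde G'|\le Ce^{-(\kappa+\eps)|x|},\qquad \gamma:=c^2\Big(\frac{\mathrm dc^2}{\mathrm d\kappa}\Big)^{-1}.
\]
\end{lemma}
\begin{proof}
The Fourier transform of $G-a/c^2$ is $\hat a^2/(c^2(c^2-\hat a))$, where $\hat a(k)=4k^{-2}\sin^2(k/2)$. It is $O(|k|^{-4})$ in horizontal strips. For $|\mathrm{Im}\,k|\le\kappa$ we have $|\hat a(k)|\le\hat a(i\,\mathrm{Im}\,k)\le c^2$, and $|\hat a(k)|=c^2$ only at $k=\pm i\kappa$. These two zeros of $c^2-\hat a$ are simple and merge into a double zero at $c=1$. By compactness of $[1,c_1]$, there is no other zero in $|\mathrm{Im}\,k|\le\kappa+\eps$ for some uniform $\eps$. Shifting the contour to the boundary of this strip gives the claim.
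\end{proof}

\paragraph{A priori properties}

\begin{lemma}[shape, energy flux, and amplitude]\label{l:shape}
After a shift, any solitary wave is smooth, positive, and even, with $u',v'<0$ on $(0,\infty)$. It satisfies $f(u(0))>c^2u(0)$ and
\begin{gather}
A(v\,w_-)=c\,\big(\hf v_-^2+V(u)\big),\label{flux}\\
2V(r)\le c^2r^2\qquad\text{for }0\le r\le u(0).\label{amp}
\end{gather}
\end{lemma}
\begin{proof}
\step{Shape}Smoothness follows from \eqref{tw} and positivity from \eqref{fix}. For $x>\lambda$, the function $d_\lambda(x):=u(2\lambda-x)-u(x)$ satisfies
\[
d_\lambda(x)=\int_\lambda^\infty\big(G(x-y)-G(x+y-2\lambda)\big)\big(N(u(2\lambda-y))-N(u(y))\big)\dd y ,
\]
and the kernel lies strictly between $0$ and $G(x-y)$. The negative part, extended by zero, thus obeys $d_\lambda^-\le G*(N'(u)d_\lambda^-)$. Fix $L$ with $\|G\|_1N'(u)\le\hf$ outside $[-L,L]$. Then $d^-_\lambda=0$ as soon as $\{d_\lambda^->0\}\cap[-L,L]$ has sufficiently small measure, and in particular for $\lambda\ge L$.

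If $d_\lambda\ge0$, then either $d_\lambda\equiv0$, or $d_\lambda>0$ and the smallness condition persists for nearby $\lambda$. Since $d_\lambda\ge0$ fails for very negative $\lambda$, there is $\lambda_0$ with $d_{\lambda_0}\equiv0$ and $d_\lambda\ge0$ for $\lambda\ge\lambda_0$. Shifting $\lambda_0$ to $0$ makes $u$ even and unimodal. The strict inequalities follow from $u'=G*(N'(u)u')$, from $cv'=w_+-w_-$, and from \eqref{ev} at $x=0$.

\step{Flux and amplitude}Both sides of \eqref{flux} vanish at infinity and have the derivative $(vw_-)_+-(vw_-)_-$. At $x=0$, the identity reads
\[
c^2V(u(0))=\int_0^1w(t)\,I(1-t)\dd t,\qquad I(s):=\int_0^sw\dd x .
\]
On $(0,1)$, the function $w(t)$ decreases and $I(1-t)/(1-t)$ increases. By \eqref{ev}, both have mean $c^2u(0)$ with respect to the probability measure $2(1-t)\dd t$. Chebyshev's inequality gives $2c^2V(u(0))\le c^4u(0)^2$, and \eqref{amp} follows since $V(r)/r^2$ increases.
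\end{proof}

From now on all waves are even. We write $C_0$ for the continuous functions that vanish at infinity.

\begin{lemma}[compactness and tails]\label{l:tail}
Let $K\subset(1,\infty)$ be compact. The set of waves $(c,u)$ with $c\in K$ is compact in $\R\times C_0$. Uniformly on this set, $e^{\kappa|x|}u(x)$ converges as $|x|\to\infty$ to a limit that is bounded and bounded away from zero, and $m_0(x),m_1(x)\to1$.
\end{lemma}
\begin{proof}
By Lemma \ref{l:shape}, the amplitudes lie in a compact subset of $(0,R)$, so the profiles are uniformly Lipschitz. Any sequence therefore has a subsequence that converges locally uniformly to a nontrivial unimodal solution to \eqref{tw} and \eqref{flux}. Its limit $r$ at infinity satisfies $f(r)=c^2r$ and $2V(r)=rf(r)$, so $r=0$ by strict convexity of $f$. Unimodality then makes the convergence uniform.

Choose $\delta>0$ with $\delta\int Ge^{3\kappa|x|/4}\dd x\le\hf$ for all $c\in K$. By compactness, $N(u)\le C\mathbf 1_{[-L,L]}+\delta u$ with uniform $C$ and $L$. Iterating \eqref{fix} yields $u\le Ce^{-3\kappa|x|/4}$, and hence $N(u)\le Ce^{-3\kappa|x|/2}$. Lemma \ref{l:G} now gives $e^{\kappa|x|}u(x)\to\gamma\int e^{\kappa y}N(u)\dd y$ uniformly. The profiles $w$ and $v$ have the same asymptotics because $f'(0)=1$ and $Ae^{\pm\kappa x}=ce^{\pm\kappa x}$.
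\end{proof}

\paragraph{Existence and uniqueness}

\begin{lemma}[nondegeneracy]\label{l:nondeg}
The equation $\phi=G*(N'(u)\phi)$ has no even solution $0\ne\phi\in C_0$.
\end{lemma}
\begin{proof}
\step{Positivity on a hyperplane}Let $Q(\varphi):=\int c^2\varphi^2-f'(u)(A\varphi)^2\dd x$. We claim that $Q(\varphi)>0$ for each even $0\neq\varphi\in L^2$ with $(A\varphi)(0)=0$.

For $x>0$ put $I_x:=[\,|x-\hf|,x+\hf]$, and note that $y\in I_x$ if and only if $x\in I_y$. Odd functions $g$ satisfy $(Ag)(x)=\int_{I_x}g$. For our $\varphi$, the condition $\int_0^{1/2}\varphi=0$ gives $(A\varphi)(x)=\int_{I_x}s_x\varphi$, where $s_x=1$ for $x\ge\hf$ and $s_x(y)=\mathrm{sgn}(y-\hf)$ otherwise. The odd function $\mu:=-v'$ is positive on $(0,\infty)$ and solves $c^2\mu=A(f'(u)A\mu)$. The Cauchy-Schwarz inequality thus yields
\[
\int_0^\infty f'(u)(A\varphi)^2\dd x\le\int_0^\infty f'(u)\,(A\mu)\int_{I_x}\frac{\varphi^2}{\mu}\dd y\dd x=c^2\int_0^\infty\varphi^2\dd y .
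\]
Equality would make $\varphi/\mu$ constant on $(0,\infty)$, which contradicts $(A\varphi)(0)=0$.

\step{Conclusion}An even solution $\phi$ belongs to $L^2$, and $\varphi:=c^{-2}A(f'(u)\phi)$ satisfies $A\varphi=\phi$ and lies in the kernel of $Q$. Choose $\lambda$ with $A(\varphi-\lambda v)(0)=0$. Since $\int v^2=\int uw$, we have
\[
Q(\varphi-\lambda v)=\lambda^2Q(v)=\lambda^2c^2\int u\,\big(f(u)-uf'(u)\big)\dd x ,
\]
and the last integral is negative. The first step gives $\lambda=0$ and then $\varphi=0$.
\end{proof}

\begin{proposition}[global branch]\label{p:branch}
For each $c>1$ there is exactly one even solitary wave. Locally in $c$, the profiles and their derivatives depend smoothly on $c$ in the supremum norm with weight $e^{\nu|x|}$, for any $\nu<\kappa$. Moreover, $\|\cB\|$ is continuous in $c$.
\end{proposition}
\begin{proof}
The linearization of \eqref{fix} on even functions in $C_0$ is a compact perturbation of the identity, and it is invertible by Lemma \ref{l:nondeg}. Each wave therefore lies on a locally unique smooth curve of solutions. These are again solitary waves because $N\ge0$. By Lemma \ref{l:tail}, the number of waves is finite and locally constant in $c$, and Lemma \ref{l:sonic} in the appendix shows that it equals one. The implicit function theorem applies in the same way in the weighted spaces, and \eqref{tw} controls the $x$-derivatives. Finally, $m_0$ and $m_1$ are continuous in $c$ with values in $L^\infty$, by the uniformity in Lemma \ref{l:tail}.
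\end{proof}

\section{Linear eigenvalue problem for the reduced stiffness profiles}\label{s:lin}

We now show that $\|\cB\|=c$ is impossible. Suppose that it holds. Since $m_0,m_1\to1$ at infinity, $\cB-A$ is compact, while $\|A\|=1<c$. The norm of $\cB$ is therefore attained, and it is attained at a nonnegative function because the kernel is nonnegative. This provides nontrivial $\varphi,\psi\ge0$ in $L^2$ with
\begin{equation}\label{crit}
c\,\varphi=m_0A\psi,\qquad c\,\psi=m_1A\varphi .
\end{equation}
Both functions are continuous. They are also integrable, as one sees by iterating $\varphi+\psi\le\theta A(\varphi+\psi)+C\mathbf 1_{[-L,L]}$, which holds with some $\theta<1$. For $g\in C^1([0,u(0)])$ we define
\[
\Lambda[g]:=\int_\R g'(u)\,v_+A\varphi-c\,g(u)\,\varphi_-\dd x .
\]

\paragraph{Consequences of the conservation laws}

\begin{lemma}[two identities]\label{l:id}
There is a constant $\tau$ such that
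\[
\Lambda[V/f]=-c\,\tau H,\qquad \Lambda[1-c^2r/f]=2c\,\tau\int_\R w\dd x .
\]
\end{lemma}
\begin{proof}
\step{A Wronskian}We set
\[
\tau:=A\Big(\frac{\varphi_-}{w}+\frac{\psi}{v_-}\Big)-\Big(\frac{A\varphi}{w}\Big)_--\frac{A\psi}{v}.
\]
Using $(Ag)'=g_+-g_-$ we compute
\[
\tau'=\varphi\Big(\frac1{w_+}-\frac1{w_-}\Big)-\Big(\frac1v\Big)'A\psi+\Big[\psi\Big(\frac1{v_+}-\frac1{v_-}\Big)-\Big(\frac1w\Big)'A\varphi\Big]_- .
\]
By \eqref{tw} and \eqref{defm} we have $c(1/v)'=m_0(1/w_+-1/w_-)$ and $c(1/w)'=m_1(1/v_+-1/v_-)$. Hence \eqref{crit} implies that $\tau$ is constant. For any $h$ with $|h|\le Cu$ it follows that
\begin{equation}\label{test}
\tau\int h=\int(Ah)\Big(\frac{\varphi_-}w+\frac\psi{v_-}\Big)-\int\frac{h_+A\varphi}{w}-\int\frac{hA\psi}{v},
\end{equation}
where all integrals converge absolutely by Lemma \ref{l:tail}. We also rewrite \eqref{crit} as
\begin{equation}\label{crit2}
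w_-A\psi=\frac{c\,v^2\varphi}{w_+},\qquad \frac{c\,\psi}{v_-}=\frac{f'(u)}{w^2}\,v_+A\varphi .
\end{equation}
Below, $V$, $f$, and $f'$ are evaluated at $u$.

\step{Energy}For $h=vw_-$, formulas \eqref{flux}, \eqref{test}, and \eqref{crit2} give
\[
c\,\tau H=\frac c2\int\frac{v^2\varphi}{w_+}+\frac c2\int v_-\psi+c\int\frac Vf\varphi_-+\int\Big(\frac{Vf'}{f^2}-1\Big)v_+A\varphi-\int w_-A\psi .
\]
Each of the first two terms equals $\hf\int w_-A\psi$, by \eqref{crit2} and by $cv_-=Aw_-$, respectively. They cancel the last term, and what remains is $-\Lambda[V/f]$.

\step{Momentum and compression}For $h=w_-+cv$ we have $Ah=cv_-+c^2u$ and $\int h=2\int w$. Therefore
\[
2\tau\int w=c\int\frac{v\varphi}{w_+}+c\int\psi+c^2\int\frac uf\varphi_-+c\int\Big(\frac{uf'}{f^2}-\frac1f\Big)v_+A\varphi-\int A\varphi-\int\frac{w_-A\psi}v-c\int A\psi .
\]
The first two terms cancel the last two, and what remains is $c^{-1}\Lambda[1-c^2r/f]$.
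\end{proof}

\begin{lemma}[sign of the functional]\label{l:sign}
If $rg'(r)>g(r)$ for $0<r\le u(0)$, then $\Lambda[g]>0$.
\end{lemma}
\begin{proof}
We have $\Lambda[g]=\int\varphi\,\Pi\dd x$ with $\Pi:=A(g'(u)v_+)-c\,g(u_+)$. This function is even, because $v_+-v_-=cu'$ gives
\[
\Pi(x)-\Pi(-x)=cA(g'(u)u')-c\,\big(g(u_+)-g(u_-)\big)=0 .
\]
For $x\ge0$ put $s:=u(x+\hf)$. Then $cs=(Av_+)(x)$, so
\[
\Pi(x)=\int_{x-1/2}^{x+1/2}\Big(g'(u(y))-\frac{g(s)}s\Big)v_+(y)\dd y .
\]
On this interval $r:=u(y)\ge s$. Since $g(r)/r$ increases, we get $g'(r)>g(r)/r\ge g(s)/s$. Thus $\Pi>0$.
\end{proof}

\paragraph{The role of the potential}
By Lemma \ref{l:id}, the functional $\Lambda$ vanishes at
\begin{equation}\label{defg}
g(r):=\frac{V(r)}{f(r)}+\Gamma\Big(1-\frac{c^2r}{f(r)}\Big),\qquad \Gamma:=\frac{H}{2\int w\dd x}>0 .
\end{equation}
The next lemma holds for every solitary wave and does not use \eqref{crit}.

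\begin{lemma}[constitutive inequality]\label{l:const}
The function \eqref{defg} satisfies $rg'(r)>g(r)$ for $0<r\le u(0)$.
\end{lemma}
\begin{proof}
\step{Two ratios}For $0<r<R$ let
\[
X:=\frac{2Vf'}{f^2}-1,\qquad Y:=1-\frac{2V}{rf},\qquad\text{so that}\qquad\frac{rf'}f=\frac{1+X}{1-Y}.
\]
Strict convexity of $f$ gives $0<Y<1$, and $(2Vf'-f^2)'=2Vf''$ gives $X>0$. By \eqref{cond} we have $((f')^2/f'')'\ge\frac34f'$, and hence $ff''<\frac43(f')^2$. This implies $(f^2/f')'>\frac23f$, so $f^2/f'>\frac23V$. In other words, $X<2$.

\step{A convexity property}The function $\rho:=f/r$ is strictly increasing. We claim that $e:=\hf f+V/r$ is a convex function of $\rho$. Indeed,
\[
\lambda:=\frac{e'}{\rho'}=\frac{\hf r^2f'+rf-V}{rf'-f},\qquad
\lambda'=\frac{rf''\,\Psi}{2(rf'-f)^2},\qquad
\Psi:=\frac{4f'}{f''}(rf'-f)-3rf+2V .
\]
Moreover, $\Psi(0)=0$ and $\Psi'=\big(5-4f'f'''/(f'')^2\big)(rf'-f)\ge0$, so $\lambda'\ge0$. In terms of the two ratios we find
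\[
\lambda=r\,\frac{2+X-Y^2}{2(X+Y)},\qquad \lambda\rho-e=f\,\frac{(2-X)(1-Y)}{2(X+Y)}>0 .
\]

\step{Lower bound for the energy}Fix $0<r\le u(0)$, and evaluate $X,Y,\lambda,\rho,e$ at $r$ unless indicated otherwise. By \eqref{tw} we have $\int v^2=\int uw$ and $\int u\rho(u)=\int w=c^2\int u$. The tangent inequality $e(u)\ge e+\lambda(\rho(u)-\rho)$ therefore yields
\[
H=\int u\,e(u)\dd x\ge\Big(\lambda-\frac{\lambda\rho-e}{c^2}\Big)\int w\dd x .
\]
The amplitude bound \eqref{amp} reads $c^2\ge(1-Y)f/r$. We thus obtain
\[
\Gamma\ge r\,\frac{2X-Y^2}{4(X+Y)},\qquad \frac{c^2r^2f'}{f^2}-1\ge X .
\]
Consequently,
\[
rg'-g=\Gamma\Big(\frac{c^2r^2f'}{f^2}-1\Big)-\frac r2(X-Y)\ge\Gamma X-\frac r2(X-Y)\ge\frac{r\,Y^2(2-X)}{4(X+Y)}>0 .\qedhere
\]
\end{proof}

\begin{proposition}[bound for the Krein-Rutman eigenvalue]\label{p:KR}
We have $\|\cB\|<c$ for all $c>1$.
\end{proposition}
\begin{proof}
If $\|\cB\|=c$, then the function \eqref{defg} satisfies $\Lambda[g]=0$ by Lemma \ref{l:id}, but $\Lambda[g]>0$ by Lemmas \ref{l:sign} and \ref{l:const}. The continuous function $c-\|\cB\|$ therefore has no zero. It is positive near $c=1$ by Lemma \ref{l:sonic}.
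\end{proof}

\section{Floquet multipliers and dynamical stability}\label{s:stab}

Let $x_n(t):=n/2-ct$. We study linear chains
\begin{equation}\label{lin}
\dot\eta_n=q_{n-1}\eta_{n-1}-q_{n+1}\eta_{n+1},\qquad q_n(t)=d_n(x_n(t)),
\end{equation}
with two bounded coefficient profiles $d_0,d_1$. Indices of profiles are always read modulo $2$. The linearization of \eqref{chain} at $y^c$ corresponds to $(d_0,d_1)=(1,f'(u))$. The adjoint equation is
\begin{equation}\label{adj}
\dot F_n=q_n(F_{n-1}-F_{n+1}).
\end{equation}
Given solutions $\eta$ and $F$ for which the following sums are finite or converge exponentially, we define
\begin{equation}\label{darb}
E_n:=\sum_{k>n}F_k\eta_k,\qquad Z_n:=\frac{E_n}{F_n},\qquad \tilde\eta_n:=Z_{n-1}-Z_{n+1}-\eta_{n+1},\qquad \tilde q_n:=q_n\frac{F_{n-1}F_{n+1}}{F_n^2}.
\end{equation}

\begin{lemma}[Darboux transformation]\label{l:darb}
Whenever $F_{n-1}F_nF_{n+1}\neq0$, we have
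\begin{equation}\label{darb2}
\tilde\eta_n=\frac{E_{n-1}}{F_{n-1}}-\frac{E_n}{F_{n+1}},\qquad \dot Z_n=q_{n+1}\eta_{n+1}+\tilde q_n\tilde\eta_n .
\end{equation}
If the second identity holds for all $n$, then $\tilde\eta$ solves \eqref{lin} with coefficients $\tilde q_n$.
\end{lemma}
\begin{proof}
The first identity follows from $E_n=F_{n+1}\eta_{n+1}+E_{n+1}$. By \eqref{lin} and \eqref{adj}, the sum for $\dot E_n$ telescopes to $q_n\eta_nF_{n+1}+F_nq_{n+1}\eta_{n+1}$. Hence
\[
\dot Z_n-q_{n+1}\eta_{n+1}=\frac{q_n}{F_n^2}\big(F_{n+1}E_{n-1}-F_{n-1}E_n\big)=\tilde q_n\tilde\eta_n .
\]
The last claim follows by differentiating the definition of $\tilde\eta_n$.
\end{proof}

\paragraph{Coefficients with compact support}
Suppose that $d_0,d_1$ are bounded, continuous, and positive on a bounded interval $I=(l_-,l_+)$ and vanish elsewhere. A \emph{mode} with parameter $z\in\mathbb C\setminus\{0\}$ is a nontrivial solution $\eta_n=z^n\psi_n(x_n)$ whose profiles $\psi_0,\psi_1$ vanish for large $x$. Integrating \eqref{lin}, we see that modes are characterized by
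\[
\psi_i(x)=(\cK_z\psi)_i(x):=\frac1c\int_Ik_z(y-x)\,(d_{1-i}\psi_{1-i})(y)\dd y,\qquad k_z:=z^{-1}\mathbf 1_{(-1/2,\infty)}-z\,\mathbf 1_{(1/2,\infty)} .
\]
In particular, $\psi_i(x)=0$ for $x\ge l_++\hf$. The operator $\cK_z$ is compact on $C(\bar I)^2$, and for $0<z\le1$ we have $zk_z\ge k_1=\mathbf 1_{(-1/2,1/2]}$. For such $z$, its spectral radius $\varrho(z)$ is positive and continuous, has a strictly positive eigenfunction by the Krein-Rutman theorem, and satisfies
\begin{equation}\label{rho}
\varrho(1)\le z\,\varrho(z).
\end{equation}

\begin{proposition}[multipliers are real]\label{p:real}
If $\varrho(1)<1$, then every mode satisfies $z^2\in(0,1)$.
\end{proposition}
\begin{proof}
We use induction on $\lceil2|I|\rceil$. If $|I|\le\hf$, then $\cK_z=z^{-1}\cK_1$, and $\cK_1$ has rank two with nonzero eigenvalues $\pm\varrho(1)$. Thus $z^2=\varrho(1)^2$. Now let $|I|>\hf$.

\step{Shortening the support}By \eqref{rho} there is $\zeta\in(0,1)$ with $\varrho(\zeta)=1$. Let $\eta^*$ be the corresponding mode with profiles $\psi_i^*>0$ on $\bar I$, and set
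\[
F_n:=\zeta^n\Phi_n(x_n),\qquad \Phi_i(x):=\frac1c\int_x^\infty d_i\psi_i^*\dd y .
\]
Then $\dot F_n=q_n\eta_n^*$ and $\eta_n^*=F_{n-1}-F_{n+1}$, so $F$ solves \eqref{adj}. Moreover, $\Phi_i(x)>0$ exactly for $x<l_+$.

We apply \eqref{darb} to a mode $\eta$ with parameter $z$, with the convention $Z_n=\tilde q_n=0$ for $x_n\ge l_+$. The profiles $\tilde d_i$ of $\tilde q$ are bounded, continuous, and positive on $\tilde I:=(l_-,l_+-\hf)$ and vanish elsewhere. The second identity in \eqref{darb2} holds for $x_n<l_+-\hf$ by Lemma \ref{l:darb}, and for $x_n>l_+-\hf$ because all its terms vanish. Hence $\tilde\eta$ is either zero or a mode with parameter $z$ for the shorter interval $\tilde I$.

\step{The hypothesis is inherited}The functions $g_i:=1/\Phi_i$ are positive and nondecreasing on $(-\infty,l_+)$. For $y\in\tilde I$, equation \eqref{adj} gives
\[
c\,g_{1-i}'(y)=\tilde d_{1-i}(y)\big(\zeta^{-1}g_i(y+\hf)-\zeta g_i(y-\hf)\big)\ge\tilde d_{1-i}(y)\int_{\tilde I}k_\zeta(y-x)\,g_i'(x)\dd x .
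\]
We multiply by the component $\tilde\psi_{1-i}(y)$ of the positive eigenfunction of $\tilde\cK_\zeta$, integrate over $\tilde I$, and sum over $i$. Since $g_i'$ is bounded and positive on $\tilde I$, this yields $\tilde\varrho(\zeta)\le1$. By \eqref{rho} we get $\tilde\varrho(1)\le\zeta<1$. If $\tilde\eta\not\equiv0$, the induction hypothesis thus gives $z^2\in(0,1)$.

\step{The kernel of the transformation}Suppose that $\tilde\eta\equiv0$. At a fixed time, let $n_0$ be the index with $l_+\le x_{n_0}<l_++\hf$. For $n>n_0$ we have $\eta_n=0$. For $n<n_0$, the entry $\tilde\eta_n$ equals $F_n\eta_n/F_{n-1}$ plus a linear combination of the $\eta_k$ with $k>n$. So $\eta_{n_0}$ determines $\eta$, and the kernel has dimension at most one. It contains $\eta^*$, for which $E_n=F_nF_{n+1}$ and $Z_n=F_{n+1}$. Therefore $\eta(t)=\lambda(t)\eta^*(t)$, and $\lambda$ is constant because both sequences solve \eqref{lin}. Hence $z^2=\zeta^2$.
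\end{proof}

\paragraph{The reduced chain}
We return to a solitary wave. By Proposition \ref{p:KR}, every sufficiently small $\nu>0$ satisfies
\begin{equation}\label{nu}
\nu<\kappa,\qquad e^{\nu/2}\|\cB\|<c .
\end{equation}
We work in the space $\ell^2_\nu$ with norm $\|e^{\nu n/2}\eta_n\|_{\ell^2}$. The \emph{monodromy operator} of \eqref{lin} maps $(\eta_n(0))$ to $(\eta_{n+2}(1/c))$. We denote it by $\cM$ for the profiles $(1,f'(u))$, by $\tilde\cM$ for $(m_0,m_1)$, and by $\cN$ for $(1,1)$. Since $\nu<\kappa$, we can fix $\theta$ with
\[
\exp\big(-\nu+2c^{-1}\sinh(\nu/2)\big)<\theta<1 .
\]

\begin{proposition}[spectrum of the reduced chain]\label{p:red}
For $|\lambda|>\theta$, the operators $\lambda-\cM$ and $\lambda-\tilde\cM$ are Fredholm of index zero. All eigenvalues of $\tilde\cM$ in this region lie in $(\theta,1)$.
\end{proposition}
\begin{proof}
\step{Cut-off}For $1\le L\le\infty$, let $\tilde\cM_L$ and $\cN_L$ be the monodromy operators obtained after multiplying the coefficient profiles by $a(x/L)$. With $a_n:=a(x_n/L)$, the chain that defines $\cN_L$ satisfies
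\[
\Big(\frac{\mathrm d}{\mathrm dt}+2\nu c\Big)\sum_ne^{2\nu x_n}|\eta_n|^2=2\sum_ne^{\nu(x_n+x_{n+1})}\big(e^{\nu/2}a_n-e^{-\nu/2}a_{n+1}\big)\mathrm{Re}(\bar\eta_n\eta_{n+1}).
\]
The modulus of the bracket on the right is at most $2\sinh(\nu/2)+O(1/L)$. Hence $\|\cN_L\|\le\theta$ for all large $L\le\infty$.

The profiles $m_i-1$ and $f'(u)-1$ vanish at infinity. By Duhamel's formula, $\tilde\cM_L-\cN_L$ and $\cM-\cN$ are therefore compact, which proves the Fredholm property. As $L\to\infty$, the propagators and their adjoints converge strongly, while the compact factor in Duhamel's formula converges in norm. Consequently,
\[
\cT_L(\lambda):=(\lambda-\cN_L)^{-1}(\tilde\cM_L-\cN_L)\to\cT_\infty(\lambda)
\]
in norm, locally uniformly in $|\lambda|>\theta$.

\step{Finite $L$}An eigenvector of $\tilde\cM_L$ with eigenvalue $\lambda=z^2$, $|\lambda|>\theta$, generates a solution $z^n\psi_n(x_n)$ whose profiles are constant for $x>L+\hf$. These constants vanish because $|\lambda|>e^{-\nu}$, so the solution is a mode. The eigenvalue equation for $\cK_1$ shows that $c\varrho(1)\le\|\sqrt{d_0}A\sqrt{d_1}\|\le\|\cB\|<c$. Proposition \ref{p:real} thus gives $\lambda\in(0,1)$.

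\step{Passage to the limit}By the analytic Fredholm theorem, the eigenvalues of $\tilde\cM$ in $|\lambda|>\theta$ are isolated. Suppose that one of them lies outside $[0,1]$, and take a small closed disc around it. For large $L$, the operator $(1-\cT_L)^{-1}$ is analytic on this disc and bounded on its boundary uniformly in $L$. By the maximum principle it is uniformly bounded at the center. Then $1-\cT_\infty$ is invertible there, a contradiction.

Finally, a fixed vector of $\tilde\cM$ gives profiles with $e^{\nu x}\psi_i\in L^2$ and $c\psi_i=A(m_{1-i}\psi_{1-i})$. The functions $\phi_i:=e^{\nu x}\sqrt{m_i}\,|\psi_i|$ satisfy $c\phi_0\le e^{\nu/2}\cB\phi_1$ and $c\phi_1\le e^{\nu/2}\cB^*\phi_0$. They vanish by \eqref{nu}.
\end{proof}

\paragraph{Nonlinear stability}
The symplectic form of the chain is $\Omega(\xi,\eta)=\sum_n\eta_n\sum_{k\ge0}\xi_{n-1-2k}$. It is conserved if $\xi$ and $\eta$ solve the linearized chain, because the inner sums then solve \eqref{adj}. We use the following result from \cite[Theorem 1.1]{FP02}; see \cite{HM19} for an earlier application to large waves.

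\begin{theorem}[Friesecke and Pego]\label{t:FP}
Let $V$ be smooth with $V''>0$. Consider a family $y^c$ of supersonic solitary waves that depends smoothly on speed and phase in $\ell^2_\nu\cap\ell^2_{-\nu}$, where $\nu>0$ is small. Suppose that at a given speed $H'(c)\ne0$, and that there are $C,\eps'>0$ such that each solution $\eta$ to the linearized chain in $\ell^2_\nu$ with $\Omega(\dot y^c,\eta)=\Omega(\partial_cy^c,\eta)=0$ satisfies
\begin{equation}\label{decay}
\|e^{\nu x_n(t)}\eta_n(t)\|_{\ell^2}\le Ce^{-\eps'(t-s)}\|e^{\nu x_n(s)}\eta_n(s)\|_{\ell^2}\qquad\text{for }t\ge s .
\end{equation}
Then the third statement of Main Result \ref{main} holds at this speed.
\end{theorem}

The conclusion concerns only solutions that stay uniformly close to the waves. We may therefore modify our potential outside a neighborhood of $[0,u(0)]$ so that it is smooth with $V''>0$ on $\R$.

\begin{proof}[Proof of Main Result \ref{main}]
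The first statement follows from Lemmas \ref{l:shape} and \ref{l:tail} and Proposition \ref{p:branch}.

\step{Removing the neutral modes}Let $F_n:=v(x_n)$ for even $n$ and $F_n:=w(x_n)$ for odd $n$. Then $\dot y^c_n=F_{n-1}-F_{n+1}$, so $F$ is a positive solution to \eqref{adj} for the linearized chain. The profiles of the corresponding $\tilde q$ are exactly $m_0$ and $m_1$.

Let $\mathsf X_0\subset\ell^2_\nu$ be the kernel of the conserved functional $\sum_nF_n\eta_n=-\Omega(\dot y^c,\eta)$ at $t=0$. On $\mathsf X_0$ we also have $E_n=-\sum_{k\le n}F_k\eta_k$. We use this formula for $n<0$ and the original one for $n\ge0$. Lemma \ref{l:tail} then gives
\[
|Z_n|\le C\sum_ke^{-\kappa|n-k|/2}|\eta_k| .
\]
Since $\nu<\kappa$, the map $\cS\eta:=\tilde\eta$ is bounded from $\mathsf X_0$ to $\ell^2_\nu$, and the same bound holds locally uniformly in time. By Lemma \ref{l:darb},
\begin{equation}\label{inter}
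\cS\cM=\tilde\cM\cS\quad\text{on }\mathsf X_0,\qquad \ker\cS=\mathrm{span}\{\dot y^c\}.
\end{equation}
For the second claim, note that $\tilde\eta=0$ holds if and only if $E_n/(F_nF_{n+1})$ is independent of $n$.

\step{Monotonicity of the energy}The lattice energy of $y^c$ is constant in time. It thus equals its average over one period, which is $H(c)$. Hence $H'(c)=\sum_nF_n\partial_cy^c_n$. Differentiating $y^c_{n+2}(1/c)=y^c_n(0)$ gives
\begin{equation}\label{jordan}
\cM\,\partial_cy^c=\partial_cy^c+c^{-2}\dot y^c,\qquad\text{while}\qquad\cM\dot y^c=\dot y^c .
\end{equation}
If $H'(c)=0$, then $\partial_cy^c\in\mathsf X_0$, and $\cS\partial_cy^c$ is a fixed vector of $\tilde\cM$. It vanishes by Proposition \ref{p:red}. So $\partial_cy^c$ is a multiple of $\dot y^c$, which contradicts \eqref{jordan}. Thus $H'$ has no zero.

We have $H\to0$ as $c\searrow1$ by Lemma \ref{l:sonic}. On the other hand, $cu(0)=(Av)(0)\le\|v\|_2$ and $f(u(0))>c^2u(0)$ imply $H\ge\hf c^2u(0)^2\to\infty$ as $c\to\infty$. This proves the second statement.

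\step{Stability}The subspace $\mathsf X_1:=\{\eta\in\mathsf X_0:\Omega(\partial_cy^c,\eta)=0\}$ is closed, invariant under $\cM$, and of finite codimension. Summation by parts gives $\Omega(\partial_cy^c,\dot y^c)=H'(c)$, so $\dot y^c\notin\mathsf X_1$ and $\cS$ is injective on $\mathsf X_1$. By the Fredholm property, any spectral value of $\cM|_{\mathsf X_1}$ with modulus $\ge1$ would be an eigenvalue. By \eqref{inter} it would also be an eigenvalue of $\tilde\cM$, which Proposition \ref{p:red} excludes. The spectral radius of $\cM|_{\mathsf X_1}$ is therefore less than $1$. This gives \eqref{decay}, and Theorem \ref{t:FP} applies.
\end{proof}

\paragraph{Comments}
The proof also shows that all Floquet multipliers of the wave with modulus larger than $\theta$ are real and positive. The inequality $4f'f'''\le5(f'')^2$ enters only through Lemma \ref{l:const}, and it is an equality for the inverse-square potential. We do not claim that it is necessary for stability.

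\appendix
\section{Asymptotic analysis near the speed of sound}

\begin{lemma}[near-sonic waves]\label{l:sonic}
If $c>1$ is sufficiently close to $1$, there is exactly one even solitary wave. It satisfies $H=O(\kappa^3)$ and $\|\cB\|\le1+O(\kappa^3)<c$.
\end{lemma}
\begin{proof}
Let $b:=\hf f''(0)$ and $\omega:=c^2-1=\kappa^2/12+O(\kappa^4)$. All error terms below are uniform in $x$ and over all even solitary waves.

\step{Expansions}From \eqref{amp} we get $u\le C\omega$. Since $\kappa\gamma\to6$, Lemma \ref{l:G} gives $|G'|\le C\kappa G$. We also have $|rN'|+|r^2N''|\le CN$ for small $r>0$. The formula $u^{(j)}=G'*(N(u))^{(j-1)}$ thus yields successively $|u^{(j)}|\le C\kappa^ju$ for $j=1,2,3$, and the same bounds hold for $w$. With $\mu_1:=w'/w$ and $\mu_2:=w''/w$ this means
\begin{equation}\label{taylor}
w(x+s)=w(x)\big(1+\mu_1s+\hf\mu_2s^2+O(\kappa^3)\big)\qquad\text{for }|s|\le1 .
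\end{equation}
We insert this into \eqref{ev} and into \eqref{flux}, which can be written as
\[
c^2V(u(x))=\int_0^1\int_0^{1-t}w(x+s)\,w(x-t)\dd s\dd t .
\]
Up to $O(\kappa^3)$ we obtain $\omega-bu=\mu_2/12$ and $\omega-\frac43bu=\mu_2/6-\mu_1^2/12$, that is,
\begin{equation}\label{mu}
\mu_2=12(\omega-bu)+O(\kappa^3),\qquad \mu_1^2=12\omega-8bu+O(\kappa^3).
\end{equation}
Combining \eqref{defm}, \eqref{taylor}, and \eqref{mu} we find
\begin{align*}
m_0&=1+\omega+\tfrac16\mu_2-\tfrac14\mu_1^2+O(\kappa^3)=1+O(\kappa^3),\\
m_1&=1-\omega+2bu+\tfrac13\mu_2-\tfrac14\mu_1^2+O(\kappa^3)=1+O(\kappa^3).
\end{align*}
This proves the bound for $\|\cB\|$, since $c=1+\kappa^2/24+O(\kappa^4)$.

\step{Convergence}By \eqref{mu}, the function $W(\bar x):=w(\bar x/\kappa)/\omega$ satisfies
\[
W''=W(1-bW+O(\kappa)),\qquad W(0)=\tfrac3{2b}+O(\kappa),\qquad W'(0)=0 .
\]
Hence $W$ and $U(\bar x):=u(\bar x/\kappa)/\omega$ converge locally uniformly to $U_0:=\frac3{2b}\,\mathrm{sech}^2(\bar x/2)$. The convergence is uniform by unimodality. Formula \eqref{mu} now gives $|\mu_1|\ge\kappa/2$ for $|x|\ge C/\kappa$, and so $H=O(\omega^2/\kappa)=O(\kappa^3)$.

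\step{Existence and uniqueness}The rescaled form of \eqref{fix} is
\[
U=\big(\omega\kappa^{-1}G(\cdot/\kappa)\big)*\big(\omega^{-2}N(\omega U)\big).
\]
As $\kappa\to0$, the kernel tends to $\hf e^{-|\bar x|}$ in $L^1$ by Lemma \ref{l:G}, and the nonlinearity tends to $bU^2$ in $C^1_{\rm loc}$. The linearization of the limit equation at $U_0$ is invertible on even functions in $C_0$, since the decaying solutions to $\phi''=\phi-2bU_0\phi$ are multiples of the odd function $U_0'$. For small $\kappa$, the implicit function theorem thus provides exactly one even solution in a fixed neighborhood of $U_0$. It is nonnegative because $N\ge0$. By the previous step, every even solitary wave lies in this neighborhood.
\end{proof}

\end{document}
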